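\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\OO{{\mathcal O}}
\def\II{{\mathcal I}}
\def\JJ{{\mathcal J}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\QQ{{\mathbb Q}}
\def\PPP{{\mathbb P}}
\def\lra{\longrightarrow}
\def\ot{\otimes}
\def\Pic{{\rm Pic}^0}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}

\title[Singularities of divisors on abelian varieties]{Fourier transforms, interpolation and sharp bounds for singularities of divisors on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian variety, polarization, log canonical threshold, multiplicity estimate}

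\begin{document}

\begin{abstract}
We extend the theorems of Koll\'ar, Ein--Lazarsfeld and Hacon on pluri-theta divisors to every polarization $L$ of every complex abelian variety $X$. Let $\lambda$ be the maximum of $(\chi(L)/\chi(L|_B))^{1/\codim B}$ over the proper abelian subvarieties $B$. We prove that

--- every effective $\QQ$-divisor $D\equiv L$ has log canonical threshold at least $1/\lambda$, and some such divisor has threshold less than $e/\lambda$;

--- the value $1/\lambda$ is attained only through theta divisors;

--- on abelian varieties, the multiplicity estimate of Philippon and Nakamaye for ordinary multiplicities holds without its factorial constant, and is then sharp.
\end{abstract}

\maketitle

\section*{Introduction}

If $(X,\Theta)$ is a principally polarized abelian variety (PPAV), then the pair $(X,\Theta)$ is log canonical, by a theorem of Koll\'ar \cite[17.13]{K}. Ein and Lazarsfeld \cite{EL} proved the same for every effective $\QQ$-divisor $D\equiv\Theta$, and Hacon \cite{H1} showed that $(X,D)$ is log terminal when $\lfloor D\rfloor=0$. All three proofs depend on the fact that $\OO_X(\Theta)$ has a single section.

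The study of other polarizations was begun by Hacon \cite{H2}. He noted that for a polarization of type $(d_1,\dots,d_g)$ an isogeny gives the lower bound $1/d_g$ for the log canonical threshold. He then showed that in degree $2$ the threshold is at least $1$, unless an elliptic curve splits off. Debarre and Hacon \cite{DH} and Pareschi \cite{P2} proved log canonicity, and more, on simple abelian varieties of degree $d<g$. Jiang and Liu \cite{JL} extended this to general polarized abelian varieties and treated $d=3,4$. These theorems concern degrees that are small compared with the dimension.

In this paper we find the form that Koll\'ar's theorem takes for an arbitrary polarization. For an ample $\QQ$-divisor $D$ on an abelian variety $X$ of dimension $g$, put $\chi(D)=D^g/g!$ and
$$\lambda(D)=\max_{B\subsetneq X}\left(\frac{\chi(D)}{\chi(D|_B)}\right)^{1/\codim B},$$
where $B$ runs over the proper abelian subvarieties, including $0$. Our main result (theorem \ref{main}) is that every ample effective $\QQ$-divisor satisfies
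$$\lct(D)\ \geq\ 1/\lambda(D).$$
For a principal polarization $\lambda=1$. On a simple abelian variety of degree $d$ the bound is $d^{-1/g}$, whereas for type $(1,\dots,1,d)$ the isogeny argument gives $d^{-1}$. In every ample class there is a divisor with threshold less than $e/\lambda$, where $e=2.718\ldots$ (proposition \ref{upper}). Thus the degrees of the abelian subvarieties determine the global log canonical threshold of any polarized abelian variety up to the factor $e$, whatever its dimension.

We also describe the case of equality (theorem \ref{structure}). This yields a characterization of theta divisors in which no integrality is assumed (corollary \ref{theta}): if a log canonical pair $(X,D)$ has a log canonical center with finite stabilizer, then $D^g\geq g!$, with equality exactly when $D$ is a theta divisor. The same method extends Hacon's theorem on degree $2$ to all degrees (theorem \ref{degree}). Finally it gives a sharp multiplicity estimate for divisors that are singular along a sumset (theorem \ref{zero}).

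Everything is deduced from an interpolation statement, theorem \ref{interp}. In its simplest case it says that if $Z\subsetneq X$ is a subvariety with finite stabilizer, $L$ is ample and $\II_Z\ot L$ satisfies the index theorem with index $0$, then $L$ is base point free. Hence there is no need to cut a log canonical center down to a point, as is done for instance in \cite{I}, and no constant is lost.

The proof uses Pontryagin products of sheaves, which Pareschi \cite{P1} applied to global generation. The closest argument known to us is that of Meng and Popa \cite{MP} (see also Huang and Jiang \cite{HJ}) for $\II_Z(2\Theta)$ on a PPAV. There too a map of Pontryagin products is shown to vanish, and the K\"unneth formula is then applied. The passage to $\QQ$-divisors by multiplication maps follows Pardini \cite{Pd} and Jiang--Pareschi \cite{JP}.

\setcounter{section}{-1}
\section{Notation and conventions}

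We work over $\mathbb C$. Subvarieties are reduced, irreducible and nonempty, and $X$ is an abelian variety of dimension $g\geq1$.

\medskip

$\equiv$ \quad numerical equivalence

$t_x$, $n_X$ \quad translation by $x$, multiplication by $n$

$\II_Z$ \quad ideal sheaf of the reduced closed subscheme $Z$

$\JJ(D)$ \quad multiplier ideal of the effective $\QQ$-divisor $D$

$\lct(D)$ \quad log canonical threshold, the least $c$ with $\JJ(cD)\neq\OO_X$

\medskip

Log terminal means Kawamata log terminal, that is $\JJ(D)=\OO_X$. The stabilizer of $Z$ is the group $\{x\mid Z+x=Z\}$. Let $\ell$ be a $\QQ$-divisor or a numerical class. If $T$ is a finite union of cosets of an abelian subvariety $B$ of dimension $b$, we write
$$\chi(\ell|_T)=(\ell^b\cdot T)/b!=\#(T/B)\cdot\chi(\ell|_B).$$
In particular $\chi(\ell|_0)=1$. For a coherent sheaf $\FF$ we write $\chi(\FF\langle\ell\rangle)=\int_X{\rm ch}(\FF)\exp(\ell)$. Both numbers are multiplied by $\deg h$ when all the data are pulled back by an isogeny $h$.

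The maximum defining $\lambda(\ell)$ exists, because the numbers $\chi(\ell|_B)$ are positive and have bounded denominators. We have $\lambda(t\ell)=t\lambda(\ell)$ for $t>0$.

\section{Preliminaries}

Let $\ell$ be an ample $\QQ$-class. We will say that an ideal sheaf $J\subset\OO_X$ is {\it $\ell$-acyclic} if
$$H^i(X,n_X^*J\ot L)=0$$
for all $i>0$, all $n\geq1$ and all line bundles $L$ such that $L-n_X^*\ell$ is ample.

Given effective $\QQ$-divisors $D_1,\dots,D_r$, choose $k$ such that all the $kD_j$ are integral, and put $\mathfrak a=\sum_j\OO_X(-kD_j)$. We write $\JJ(D_1,\dots,D_r)$ for the multiplier ideal $\JJ(\mathfrak a^{1/k})$.

\begin{theorem}[Vanishing]\label{van}
\

(i) If $D_1,\dots,D_r\equiv\ell$, then $\JJ(D_1,\dots,D_r)$ is $\ell$-acyclic.

(ii) If $D\equiv\ell$, the pair $(X,D)$ is log canonical and $Z$ is a union of log canonical centers, then $\II_Z$ is $\ell$-acyclic.
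\end{theorem}

Both kinds of ideals are compatible with \'etale pull-back, so it suffices to take $n=1$. Then (i) is Nadel's theorem \cite[9.4]{L}. It applies because, on a log resolution $\mu$ with $\mathfrak a\cdot\OO=\OO(-F)$, the line bundle $\OO(k\mu^*D_1-F)$ is a quotient of a direct sum of numerically trivial line bundles, and hence nef. Part (ii) is due to Ambro \cite{A} and Fujino \cite[theorem 11.1]{F}.

We need two known consequences of generic vanishing theory.

\begin{lemma}\label{top}
Let $V$ be a subvariety with finite stabilizer of an abelian variety $Y$. Then $H^{\dim V}(V,P|_V)\neq0$ for all $P\in\Pic(Y)$.
\end{lemma}

\begin{proof}
We may assume that $\dim V>0$. Let $\nu:\tilde V\to V$ be a resolution. By \cite[10.9]{U}, $\tilde V$ is of general type. It is birational to its Albanese image, so $\chi(\omega_{\tilde V})>0$ by \cite[theorem 3]{EL}. By generic vanishing \cite{GL} and semicontinuity, $h^0(\omega_{\tilde V}\ot\nu^*P^{-1})>0$ for all $P$. The trace embeds $\nu_*\omega_{\tilde V}$ in the dualizing sheaf $\omega_V$, and ${\rm Hom}(P|_V,\omega_V)$ is dual to $H^{\dim V}(V,P|_V)$.
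\end{proof}

The next lemma goes back to \cite{H1} and \cite{DH}.

\begin{lemma}\label{pos}
Let $D$ be an ample effective $\QQ$-divisor with $\lfloor D\rfloor=0$. Then $\chi(\JJ(D)\langle D\rangle)>0$.
\end{lemma}

\begin{proof}
After pulling back by some $n_X$, we may assume that $D\equiv L$ for a line bundle $L$. Since $\Pic(X)$ is divisible, we may even assume that $D\sim_\QQ L$. On a log resolution $\mu:X'\to X$ consider
$$M=K_{X'}+\mu^*L-\lfloor\mu^*D\rfloor\sim_\QQ K_{X'}+\{\mu^*D\}.$$
We use the Chen--Jiang decomposition for log terminal pairs (\cite[theorem 1.3]{J}, \cite{Me}). It says that $\mu_*\OO(M)=\JJ(D)\ot L$ is a direct sum of sheaves $q^*\FF\ot Q$, where $q$ is a quotient map of $X$ with connected fibers, $\FF$ is M-regular and $Q$ is a torsion line bundle.

Our sheaf is torsion free of rank $1$, so there is only one summand. As $\JJ(D)$ is trivial in codimension $1$, taking determinants gives $L\equiv q^*\det\FF$. Hence $q$ is an isomorphism and $\JJ(D)\ot L$ is M-regular. A nonzero M-regular sheaf has positive Euler characteristic \cite{PP}.
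\end{proof}

Finally, recall that an abelian subvariety $B\subset X$ has a complement $C$ with respect to $\ell$ \cite[5.3]{BL}. The sum map $B\times C\to X$ is an isogeny, and it pulls $\ell$ back to $\ell|_B\boxplus\ell|_C$. Therefore
\begin{equation}\label{compl}
\chi(\ell|_C)=\#(B\cap C)\cdot\frac{\chi(\ell)}{\chi(\ell|_B)}.
\end{equation}
The isogeny $C\to X/B$ has degree $\#(B\cap C)$.

\section{An interpolation theorem}

\begin{theorem}\label{interp}
Let $f:X\to Y$ be a surjective homomorphism of abelian varieties, and let $V\subsetneq Y$ be a subvariety with finite stabilizer. Let $S\subset Y$ be a nonempty finite set such that the translates $V+s$, $s\in S$, are distinct. Let $J\subset\OO_X$ be an ideal sheaf and $L$ an ample line bundle on $X$. Assume that

(i) the zero scheme $N$ of $J$ contains $Z_s:=f^{-1}(V+s)$ for all $s\in S$, and $\dim N=\dim Z_s$;

(ii) $H^i(X,J\ot L\ot P)=0$ for all $i>0$ and all $P\in\Pic(X)$.

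\noindent Then for every $x\in X$ the restriction map
$$H^0(X,L)\lra H^0(x+f^{-1}(S),L)$$
is surjective.
\end{theorem}

\begin{proof}
The hypotheses also hold for $t_x^*L$, so we may take $x=0$. Put
$$K=\ker f,\quad Z=f^{-1}(V),\quad T=f^{-1}(S),\quad T_s=f^{-1}(s),\quad r=\dim N.$$
The group $K$ may be disconnected. Since $f$ is smooth, $Z$, $Z_s$ and $T$ are reduced. Let $\phi=\sum_s\phi_s$ be a linear form on $H^0(T,L)=\bigoplus_sH^0(T_s,L)$ that vanishes on the image of $H^0(X,L)$. We fix $s\in S$ and show that $\phi_s=0$.

Let $p,q,a:X\times X\to X$ be the two projections and the sum map, and put
$$\GG=a^*J\ot q^*L\ \subset\ q^*L.$$
This sheaf is flat over $X$ via $p$, because $(p,a)$ is an automorphism of $X\times X$. Its restriction to the fiber of $p$ over a point $z$ is $t_z^*(J\ot t_{-z}^*L)$. By (ii),
\begin{equation}\label{Ri}
R^ip_*\GG=0\qquad\text{for all }i>0.
\end{equation}
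Since $a(Z\times T)\subset N$, restriction to $X\times T$ defines a map $\rho:\GG\to\II_Z\boxtimes L|_T$. We obtain a commutative diagram
$$\begin{array}{ccccc}
p_*\GG&\xrightarrow{\ p_*\rho\ }&\II_Z\ot H^0(T,L)&\xrightarrow{\ 1\ot\phi\ }&\II_Z\\
\downarrow&&\downarrow&&\downarrow\\
\OO_X\ot H^0(X,L)&\lra&\OO_X\ot H^0(T,L)&\xrightarrow{\ 1\ot\phi\ }&\OO_X
\end{array}$$
whose vertical maps are injective. The composite of the lower row is zero. Hence
\begin{equation}\label{vanish}
(1\ot\phi)\circ p_*\rho=0.
\end{equation}

We will compute the effect of this map on cohomology. Choose $P\in\Pic(Y)$ such that $\alpha:=f^*P$ is nontrivial; this excludes finitely many $P$. The group $K$ acts by translation on $\II_{Z_s}\ot\alpha$ and on its cohomology. For $\xi\in H^{r+1}(X,J\ot\alpha)$ and $u\in S$, let $\xi_u$ be the image of $\xi$ in $H^{r+1}(X,\II_{Z_u}\ot\alpha)$.

\begin{claim}\label{class}
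There is a class $\xi$ such that $\xi_s$ is nonzero and $K$-invariant, and $\xi_u=0$ for all $u\neq s$.
\end{claim}

\noindent{\it Proof of claim \ref{class}.} All cohomology groups of $\alpha$ vanish. So $\xi\mapsto(\xi_u)_u$ is identified with the restriction map
$$H^r(N,\alpha)\lra\bigoplus_{u\in S}H^r(Z_u,\alpha).$$
No two of the $Z_u$ have a common component. Thus $\OO_N\to\bigoplus_u\OO_{Z_u}$ has cokernel supported in dimension less than $r$, and its kernel is supported in dimension at most $r$. It follows that the restriction map is surjective.

It remains to find a nonzero invariant class in $H^r(Z_s,\alpha)$. Let $k=\dim K$, so that $\dim V=r-k$. By lemma \ref{top} there is a nonzero class $\eta\in H^{r-k}(V+s,P)$. Choose $\omega\in H^k(X,\OO_X)$ with nonzero restriction to the identity component of $K$. Translations fix $\omega$, so $f^*\eta\cup\omega$ is $K$-invariant. The map $\OO_Y\to R^kf_*\OO_X$ defined by $\omega$ is split by a multiple of the trace $R^kf_*\OO_X\cong R^kf_*\omega_{X/Y}\to\OO_Y$. Since
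$$H^r(Z_s,\alpha)\cong H^{r-k}(V+s,\,R^kf_*\OO_X\ot P),$$
the class $f^*\eta\cup\omega$ is nonzero. This proves the claim.

\medskip

The usual isomorphism for $P$ on $Y\times Y$ pulls back to an isomorphism $p^*\alpha\cong a^*\alpha\ot q^*\alpha^{-1}$. For any $\sigma\in H^0(X,L\ot\alpha^{-1})$ we therefore have a class
$$a^*\xi\cup q^*\sigma\ \in\ H^{r+1}(X\times X,\GG\ot p^*\alpha)\ \cong\ H^{r+1}(X,p_*\GG\ot\alpha),$$
where the isomorphism comes from (\ref{Ri}). Let
$$\zeta\in H^{r+1}(X,\II_Z\ot\alpha)\ot H^0(T,L)$$
be its image under $p_*\rho$. By naturality of the Leray edge map, the value of $\zeta$ at a point $y\in T_u$ is the restriction of $\rho(a^*\xi\cup q^*\sigma)$ to $X\times\{y\}$. That is,
$$\zeta(y)=t_y^*\xi_u\ot\sigma(y).$$
This vanishes for $u\neq s$.

For $u=s$, fix a basis of the fiber of $P$ at $s$. It trivializes $\alpha$ on $T_s$, so that $\sigma|_{T_s}\in H^0(T_s,L)$. It also gives an isomorphism $t_s^*P\cong P$. For every $y\in T_s$, the identification $t_y^*\alpha\cong\alpha$ implicit in the formula above is the pull-back of this one isomorphism. As $T_s$ is a coset of $K$ and $\xi_s$ is $K$-invariant, the nonzero class $\xi'=t_y^*\xi_s\in H^{r+1}(X,\II_Z\ot\alpha)$ does not depend on $y\in T_s$. So $\zeta=\xi'\ot\sigma|_{T_s}$, and (\ref{vanish}) gives
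\begin{equation}\label{allsigma}
\phi_s(\sigma|_{T_s})=0\qquad\text{for all }\sigma\in H^0(X,L\ot f^*P^{-1}).
\end{equation}

Now $E=f_*L$ is a vector bundle with fiber $H^0(T_s,L)$ at $s$, so $\phi_s$ defines a map $\psi:E\to k(s)$ to the skyscraper sheaf at $s$. Neither sheaf has higher cohomology after any twist by $\Pic(Y)$. Hence the Fourier transform of $\psi$ is a map of vector bundles on $\Pic(Y)$, whose fiber at $P^{-1}$ is $H^0(\psi\ot P^{-1})$. By (\ref{allsigma}) it vanishes outside a finite set. Since $\dim Y>0$, it is zero. The Fourier transform is an equivalence \cite[theorem 2.2]{M}, so $\psi=0$ and $\phi_s=0$.
\end{proof}

We apply this with the kernel of $f$ containing all $n$-torsion points.

\begin{proposition}\label{ineq}
Let $\ell$ be an ample $\QQ$-class, and let $0\neq J\subsetneq\OO_X$ be an $\ell$-acyclic ideal with zero locus $N$. Let $Z$ be an irreducible component of $N$ of maximal dimension, and let $H$ be its stabilizer. If $\Sigma\subset X$ is a nonempty finite set with $Z+\Sigma\subset N$, then
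$$0\ \leq\ \chi(J\langle\ell\rangle)\ \leq\ \chi(\ell)-\chi(\ell|_{\Sigma+H}).$$
If $H=0$, then moreover $\chi(\ell|_B)\geq1$ for every abelian subvariety $B$.
\end{proposition}

\begin{proof}
Fix a rational number $t>1$. Choose $n$ such that $n_X^*(t\ell)=n^2t\ell$ is the class of a line bundle $L$. Let $f$ be the composite of $n_X$ with the quotient map $X\to Y=X/H$. The subvariety $V=Z/H$ has trivial stabilizer. So theorem \ref{interp} applies to the ideal $n_X^*J$, with $S$ the image of $\Sigma$ in $Y$.

Choose $x\in n_X^{-1}(Z)$ and put $T=x+n_X^{-1}(\Sigma+H)$. The map $H^0(X,L)\to H^0(T,L)$ is surjective. Its kernel contains $H^0(X,n_X^*J\ot L)$, because $T\subset n_X^{-1}(N)$. Hence
$$0\leq h^0(X,n_X^*J\ot L)\leq h^0(X,L)-h^0(T,L).$$
None of these sheaves has higher cohomology. We apply Riemann--Roch and divide by $n^{2g}$, and get
$$0\leq\chi(J\langle t\ell\rangle)\leq\chi(t\ell)-\chi(t\ell|_{\Sigma+H}).$$

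If $H=0$, take $\Sigma=\{0\}$. Then $H^0(X,L)$ surjects onto $H^0(\ker n_X,L)$, and this map factors through $H^0(n_X^{-1}(B),L)$. So $n^{2g}\leq n^{2g}\chi(t\ell|_B)$. Both assertions follow as $t$ tends to $1$.
\end{proof}

\section{Polarizations of arbitrary type}

\begin{theorem}\label{main}
Let $D$ be an ample effective $\QQ$-divisor on an abelian variety $X$, and let $\lambda=\lambda(D)$. Then

(i) the pair $(X,\frac1\lambda D)$ is log canonical;

(ii) it is log terminal if and only if $\lfloor\frac1\lambda D\rfloor=0$.
\end{theorem}

Here $\lambda$ may be irrational. The two assertions mean that $\lct(D)\geq1/\lambda$, with equality exactly when some prime divisor has coefficient $\lambda$ in $D$.

\begin{proof}
Let $c=\lct(D)$, a positive rational number. The ideal $J=\JJ(cD)$ is nontrivial, and it is $cD$-acyclic by theorem \ref{van}. Apply proposition \ref{ineq} with $\Sigma=\{0\}$, and let $B\neq X$ be the identity component of $H$. We get
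$$c^g\chi(D)\ \geq\ c^{\dim B}\chi(D|_B)+\chi(J\langle cD\rangle),\qquad\chi(J\langle cD\rangle)\geq0.$$
Therefore
$$(c\lambda)^{\codim B}\ \geq\ c^{\codim B}\,\frac{\chi(D)}{\chi(D|_B)}\ \geq\ 1,$$
which proves (i). If $c\lambda=1$, then $\chi(J\langle cD\rangle)=0$, so $\lfloor cD\rfloor\neq0$ by lemma \ref{pos}. This proves one implication in (ii), and the other is clear.
\end{proof}

\begin{corollary}\label{simple}
Let $(X,L)$ be a simple polarized abelian variety of degree $d=h^0(X,L)$, and let $D\equiv L$ be an effective $\QQ$-divisor. Then $\lct(D)\geq d^{-1/g}$, and $\mult_ZD\leq d^{1/g}\codim Z$ for every subvariety $Z\subsetneq X$.
\end{corollary}

\begin{proof}
Here $\lambda=d^{1/g}$. In a log canonical pair, the multiplicity of the boundary along $Z$ is at most $\codim Z$.
\end{proof}

Theorem \ref{main} is an equality for multiples of theta divisors. It is close to the truth in every ample class:

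\begin{proposition}\label{upper}
Every ample $\QQ$-class $\ell$ contains an effective $\QQ$-divisor $D$ with $\lct(D)<e/\lambda(\ell)$.
\end{proposition}

\begin{proof}
Let $B$ attain the maximum $\lambda=\lambda(\ell)$. Let $k=\codim B$, let $C$ be the complement of $B$, and let $q:X\to X/B$ be the quotient map. There is an ample $\QQ$-class $\bar\ell$ on $X/B$ whose pull-back to $C$ is $\ell|_C$. By (\ref{compl}),
$$\bar\ell^{\,k}=k!\,\lambda^k>(k\lambda/e)^k.$$
A count of parameters gives an effective $\QQ$-divisor $\bar D\equiv\bar\ell$ with $\mult_0\bar D>k\lambda/e$.

The pull-back of $\ell-q^*\bar\ell$ to $B\times C$ is the pull-back of $\ell|_B$. So $\ell-q^*\bar\ell$ is the class of an effective $\QQ$-divisor $R$. The divisor $D=q^*\bar D+R$ has multiplicity greater than $k\lambda/e$ along $B$.
\end{proof}

\begin{remark}
A principal polarization has $\lambda=1$, because the numbers $\chi(\Theta|_B)$ are positive integers. So theorem \ref{main} contains the results of \cite{K}, \cite{EL} and \cite{H1} quoted in the introduction. The invariant $\lambda$ does not decrease under pull-back by an isogeny, and a polarization of type $(d_1,\dots,d_g)$ pulls back to $d_g$ times a principal one. Hence $\lambda\leq d_g$, and the bound $1/d_g$ of \cite{H2} also follows.
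\end{remark}

For an integral class, theorem \ref{interp} can be used without multiplication maps.

\begin{theorem}\label{degree}
Let $(X,L)$ be a polarized abelian variety of degree $d$. Then at least one of the following holds:

(i) there is an abelian subvariety $B\neq X$ such that the direct image of $L$ on $X/B$ is globally generated and
$$\chi(L|_B)+\codim B\leq d;$$

(ii) $(X,D)$ is log canonical for every effective $\QQ$-divisor $D\equiv L$.
\end{theorem}

\begin{proof}
Suppose that $c=\lct(D)<1$ for some $D\equiv L$. Let $Z$ be a component of maximal dimension of the zero locus of $J=\JJ(cD)$, and let $B$ be the identity component of its stabilizer. Theorem \ref{interp} applies to $f:X\to X/B$, with $V=Z/B$ and $S=\{0\}$. It shows that $E=f_*L$ is globally generated.

This bundle has rank $\chi(L|_B)$, and $h^0(E)=d$. It is ample, because its pull-back to the complement $C$ of $B$ is a direct sum of copies of $L|_C$. So its sections define a finite map $\PPP(E)\to\PPP^{d-1}$, and comparing dimensions gives the inequality.
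\end{proof}

\begin{remark}
If $d=2$, case (i) means that $B$ is a divisor and $L|_B$ is principal. Then $(X,L)$ is the product of a PPAV and an elliptic curve, and we recover \cite[theorem 4.1]{H2}. If $X$ is simple, then (ii) holds for $d\leq g$; for $d<g$ this is part of Pareschi's theorem \cite{P2}.
\end{remark}

\section{The case of equality}

\begin{theorem}\label{structure}
Let $D$ be an ample effective $\QQ$-divisor with $\lambda(D)\leq1$. Then there are PPAVs $(A_i,\Theta_i)$, $1\leq i\leq k$, with irreducible theta divisors, a log terminal pair $(A',D')$ with $A'$ an abelian variety, and an isogeny
$$h:X\lra A_1\times\dots\times A_k\times A'$$
such that $D=h^*(\Theta_1\boxplus\dots\boxplus\Theta_k\boxplus D')$. Here $k=0$ and $A'=0$ are allowed. The log canonical centers of $(X,D)$ are the irreducible components of the intersections of pull-backs of the $\Theta_i$.
\end{theorem}

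\begin{proof}
We use induction on $g$. By theorem \ref{main} the pair $(X,D)$ is log canonical. If $\lfloor D\rfloor=0$ it is log terminal, and we take $k=0$.

Otherwise write $D=F+R$, with $F$ a prime divisor and $R$ effective. Let $B$ be the identity component of the stabilizer of $F$. Then $F$ is the pull-back of an ample prime divisor $\Theta_1$ on $A_1=X/B$. Let $C$ be the complement of $B$ with respect to $D$, and put $m=\#(B\cap C)$ and $c=\dim C$. We use (\ref{compl}), the hypothesis $\lambda(D)\leq1$, and the fact that effective divisors on $X$ are nef:
$$m\ \geq\ \chi(D|_C)\ \geq\ \chi(F|_C)+\frac{F^{c-1}\cdot R\cdot C}{(c-1)!}\ \geq\ \chi(F|_C)\ =\ m\,\chi(\Theta_1).$$
It follows that $\chi(\Theta_1)=1$ and $F^{c-1}\cdot R\cdot C=0$. As $F|_C$ is ample, every component of $R$ is numerically trivial on $C$. Such a component contains each coset of $C$ that it meets. So $R$ is the pull-back of an effective $\QQ$-divisor $D_1$ on $X_1=X/C$, and $D$ is the pull-back of $\Theta_1\boxplus D_1$ by the isogeny
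$$h_1:X\lra A_1\times X_1.$$

If $X_1=0$ we are done. Otherwise $D_1$ is ample. Let $B_1\subsetneq X_1$ be an abelian subvariety. Its inverse image $\tilde B_1\subset X$ is connected and equals $h_1^{-1}(A_1\times B_1)$. Therefore
$$\frac{\chi(D_1)}{\chi(D_1|_{B_1})}=\frac{\chi(D)}{\chi(D|_{\tilde B_1})}\leq1.$$
So $\lambda(D_1)\leq1$, and the induction hypothesis gives $h$.

By \cite[theorem 1]{EL}, each $\Theta_i$ is normal with rational, hence canonical, singularities. By inversion of adjunction, its strict transform is the only divisor of discrepancy $-1$ on a log resolution of $(A_i,\Theta_i)$. The product of these resolutions with one of $(A',D')$ is a log resolution of the product pair. This gives the description of the centers.
\end{proof}

\begin{corollary}
Let $D$ be an ample effective $\QQ$-divisor, and let $Z$ be a subvariety of codimension $j\geq1$. Then $\mult_ZD\leq j\,\lambda(D)$. If equality holds, then $D/\lambda(D)$ is as in theorem \ref{structure} with $k\geq j$, and $Z$ is a component of the intersection of the pull-backs of $j$ of the $\Theta_i$.
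\end{corollary}

\begin{proof}
The inequality follows from theorem \ref{main}. If equality holds, then $\lambda(D)$ is rational and $Z$ is a log canonical center of $(X,D/\lambda(D))$.
\end{proof}

This extends to all polarizations the splitting theorem of Ein and Lazarsfeld \cite[corollary 2]{EL}.

\begin{corollary}\label{theta}
Let $D$ be an effective $\QQ$-divisor such that $(X,D)$ is log canonical and has a log canonical center $Z\subsetneq X$ with finite stabilizer. Then $D^g\geq g!$. Equality holds if and only if $D$ is the theta divisor of a principal polarization.
\end{corollary}

\begin{proof}
If $D$ were not ample, it would be invariant under an abelian subvariety of positive dimension, and so would all its log canonical centers. Hence $D$ is ample. By theorem \ref{van}(ii) we may apply proposition \ref{ineq} to $\II_Z$. This gives $\chi(D)\geq\#H\geq1$, where $H$ is the stabilizer of $Z$.

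Suppose that $\chi(D)=1$. Then $H=0$, and the last assertion of proposition \ref{ineq} shows that $\lambda(D)\leq1$. Let $h$ be as in theorem \ref{structure}. The center $h(Z)$ is invariant under $A'$, so $A'=0$. Then $\deg h=\chi(D)=1$, and $D=\Theta_1\boxplus\dots\boxplus\Theta_k$. The converse is clear.
\end{proof}

\section{A multiplicity estimate}

Let $\Sigma\subset X$ be a finite set containing $0$. We write $\Sigma(j)$ for the set of sums of $j$ elements of $\Sigma$, with $\Sigma(0)=\{0\}$.

\begin{theorem}\label{zero}
Let $D$ be an ample effective $\QQ$-divisor, and let $m>0$ be a rational number such that $\mult_xD\geq m$ for all $x\in\Sigma(g)$. Then there is an abelian subvariety $B\neq X$ such that
$$\left(\frac mg\right)^{\codim B}\cdot\#\left(\frac{\Sigma+B}{B}\right)\cdot\chi(D|_B)\ \leq\ \chi(D).$$
In particular, if $X$ is simple then $m\leq g\,(\chi(D)/\#\Sigma)^{1/g}$.
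\end{theorem}

\begin{proof}
Replacing $D$ by $(g/m)D$, we may assume that $m=g$. We apply the descending chain argument of \cite{Ph} to multiplier ideals. For $0\leq j\leq g$ put
$$J_j=\JJ\big(t_x^*D:\ x\in\Sigma(j)\big),$$
and let $N_j\neq X$ be the zero locus of $J_j$. All the divisors $t_x^*D$ that occur have multiplicity at least $g$ at the origin, so $0\in N_j$.

For $\sigma\in\Sigma$ and $j<g$ we have $t_\sigma^*J_j\subset J_{j+1}$. Hence $N_{j+1}+\Sigma\subset N_j$, and
$$g-1\geq\dim N_0\geq\dim N_1\geq\dots\geq\dim N_g\geq0.$$
So $\dim N_j=\dim N_{j+1}$ for some $j$. Let $Z$ be a component of $N_{j+1}$ of this dimension. It is also a component of $N_j$ of maximal dimension, and $Z+\Sigma\subset N_j$. The ideal $J_j$ is $D$-acyclic by theorem \ref{van}. Let $H$ be the stabilizer of $Z$ and $B$ its identity component. By proposition \ref{ineq},
\[\chi(D|_{\Sigma+B})\leq\chi(D|_{\Sigma+H})\leq\chi(D).\qedhere\]
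\end{proof}

\begin{remark}
The estimates of Philippon \cite{Ph} and Nakamaye \cite{N} are more general, since they allow any commutative algebraic group and derivatives along any subspace. They rest on B\'ezout inequalities, and so they compare $D^{\dim B}\cdot B$ with $D^g$. In our setting this is weaker than theorem \ref{zero} by a factor $g!/(\dim B)!$. For $\Sigma=\{0\}$ and $D=\Theta$, theorem \ref{zero} is exactly Koll\'ar's bound $\mult_0\Theta\leq g$.

The constant is optimal. Let $h$ be any isogeny from $X$ onto a product of elliptic curves, let $\Theta$ be the sum of the coordinate divisors, and take $D=h^*\Theta$ and $\Sigma=\ker h$. Then $m=g$, and for every $B$ the left hand side equals $\deg h\cdot\chi(\Theta|_{h(B)})\geq\chi(D)$.
\end{remark}

On simple abelian varieties, corollary \ref{simple} gives thresholds at least $1-o(1)$ as long as $\log d=o(g)$. Our method does not give log canonicity with coefficient exactly $1$ once $d>g$. For $g\geq2$, the image of an irreducible theta divisor under an isogeny of degree $2$ is a non-normal prime divisor of degree $2^{g-1}$. This suggests the following.

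\begin{question}
Let $D$ be a prime divisor on a simple abelian variety of dimension $g$, with $\chi(D)<2^{g-1}$. Is $D$ normal with rational singularities?
\end{question}

\end{document}
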